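\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Degenerate extrema and infinitely many simple Reeb orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a Liouville domain of dimension $2n\geq 4$ whose boundary has finitely many simple Reeb orbits. McLean bounded the rank of $SH_k(M)$ for $k\notin[1-n,n]$. We extend the bound to both ends of this interval, one of which is the degree of the unit, and we show that every class of degree less than $n$ is nilpotent. When $SH_*(M)$ is a finitely generated algebra, no exceptional degrees remain. The main step is a proof of the conjecture that a symplectically degenerate maximum, simple or not, forces infinitely many simple Reeb orbits. As an application, every contact form on a Brieskorn manifold of dimension at least $5$ with $\sum 1/a_i\leq 1$ has infinitely many simple Reeb orbits.
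\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about what symplectic homology can look like when a Reeb flow has few periodic orbits. Let $M$ be a Liouville domain of dimension $2n$. By a {\it Reeb orbit} we mean a periodic orbit of the Reeb flow on $\partial M$, and we call it {\it simple} if it is not a multiple cover. Fix a trivialization $\tau$ of the canonical bundle of $M$, a class $b\in H^2(M,\Z/2\Z)$ and a field $\K$. These determine the symplectic homology $SH_*(M,\K)$. It is an algebra whose product has degree $-n$, so its unit lies in degree $n$.

Suppose that there are finitely many simple Reeb orbits. McLean \cite{McL}, extending a theorem of Gromoll and Meyer \cite{GM}, proved that the rank of $SH_k(M,\K)$ is bounded for $k\notin[1-n,n]$ and that the growth rate of $M$ is at most $1$. A parallel result for contact homology is in \cite{HM}. We strengthen McLean's theorem as follows.

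\begin{theorem}\label{theorem:main}
Let $n\geq 2$ and assume that $\partial M$ has finitely many simple Reeb orbits. Then for all $\K$, $\tau$ and $b$:
\begin{enumerate}
\item The rank of $SH_k(M,\K)$ is bounded by a constant independent of $k\notin[2-n,n-1]$. In particular the algebra $SH_n(M,\K)$ is finite dimensional.
\item Every element of $SH_k(M,\K)$ with $k<n$ is nilpotent.
\item If $SH_*(M,\K)$ is finitely generated as an algebra, then the rank of $SH_k(M,\K)$ is bounded by a constant independent of $k\in\Z$, and it is zero for $k\ll 0$.
\end{enumerate}
\end{theorem}

The orbits are allowed to be degenerate, and nothing is assumed about their homology classes. All three statements fail for $n=1$, as the annulus shows with suitable choices of $\tau$. Statement (2) fails for $k>n$, because the Katok metrics on spheres have finitely many closed geodesics \cite{Zi} and the loop homology of a sphere has a non-nilpotent class of such a degree \cite{CJY}.

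The new input concerns {\it symplectically degenerate maxima} and {\it minima}. These are isolated orbits whose local Floer homology is non-zero in the highest, respectively lowest, degree that their mean index permits. We call them {\it extremal of sign} $\sigma=+1$, respectively $\sigma=-1$ (Definition \ref{defn:extremal}).

\begin{theorem}\label{theorem:extremal}
Let $\alpha$ be a contact form on a closed manifold $Y$ of dimension at least $3$. Let $\gamma$ be an extremal Reeb orbit of sign $\sigma$ and period $T$, not necessarily simple. Then for each $\eps>0$ and all sufficiently large integers $m$ there is a Reeb orbit whose period $T'$ satisfies
\[0<\sigma(T'-mT)<\eps.\]
Moreover, the sum of the reciprocals of the periods of the simple Reeb orbits diverges. In particular there are infinitely many simple Reeb orbits.
\end{theorem}

Results of this type originate in Hingston's work on geodesics \cite{Hi1} and in the proof of the Conley conjecture \cite{Hi2,Gi}. For Reeb flows, Ginzburg, Hein, Hryniewicz and Macarini \cite{GHHM} treated {\it simple} degenerate maxima on suitably fillable manifolds, using contact homology. Fernandes and Pering \cite{FP} gave a proof for Liouville domains using symplectic homology. They also obtained infinitely many simple orbits from a non-simple maximum whose class in $H_1(M,\Z)$ is not torsion, and from a non-nilpotent element of $SH_*(M)$ lying over a non-torsion class. They record the general non-simple case as a conjecture. Theorem \ref{theorem:extremal} proves it, and needs no filling.

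As in \cite{Gi,GG2}, we squeeze a Hamiltonian between two models. The difficulty with a non-simple orbit is that the lower model lives on a cover of a neighbourhood of the orbit and does not descend. We avoid this by using only the point class of the circle of Hamiltonian orbits lying over $\gamma^m$. The model then needs to be defined only in a small ball that travels with one of these orbits, and such a ball embeds. Part (2) of Theorem \ref{theorem:main} follows from Theorem \ref{theorem:extremal} by a subadditivity argument modelled on \cite{GG3}; a related argument appears in \cite{FP}.

We apply Theorem \ref{theorem:main} to domains with periodic Reeb flow. These always satisfy the conclusions of McLean's theorem, so that theorem gives no orbits for them.

\begin{theorem}\label{theorem:periodic}
Suppose that $\partial M$ is connected and that its Reeb flow is periodic with least common period $1$. Let $\mu$ be the mean index of the orbits of period $1$.
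\begin{enumerate}
\item If $\mu<0$, then $SH_*(M,\Z/2\Z)$ has a non-nilpotent element of degree less than $n$.
\item If $\mu=0$ and $H^1(\partial M,\Z/2\Z)=0$, then $SH_n(M,\Z/2\Z)$ has infinite rank.
\end{enumerate}
\end{theorem}

The proof is in Section \ref{section:periodic}.

\begin{corollary}\label{corollary:conley}
If $n\geq2$, then in both cases of Theorem \ref{theorem:periodic} every contact form supporting the contact structure of $\partial M$ has infinitely many simple Reeb orbits. This applies to the link of any isolated weighted homogeneous hypersurface singularity in $\C^{n+1}$, $n\geq 3$, whose degree is at least the sum of its weights. In particular it applies to the Brieskorn manifolds $\Sigma(a_0,\dots,a_n)$ with $n\geq3$ and $\sum 1/a_i\leq 1$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{corollary:conley}]
Up to sign, any supporting form comes from a Liouville domain with the same completion as $M$, and hence with the same symplectic homology algebra. So the first claim follows from Theorems \ref{theorem:main} and \ref{theorem:periodic}.

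Now let $P$ be a polynomial with weights $w_i$ and degree $D$. Its link is simply connected, is filled by the Milnor fibre, and has a contact form whose Reeb flow is the weighted circle action. The residue of $dz_0\wedge\dots\wedge dz_n/P$ trivializes the canonical bundle and has weight $\sum w_i-D$. Hence $\mu$ is a positive multiple of $\sum w_i-D\leq0$.
\end{proof}

For example, $\Sigma(4,4,4,4)$ is a circle bundle over a K3 surface. The contact Conley conjecture of \cite{GGM} concerns circle bundles over aspherical bases. Xie \cite{Xie} treats bases with $c_1=0$ and no odd rational homology, without a filling but only for non-degenerate forms.

\medskip

{\bf What remains open.} One would like the conclusion of Theorem \ref{theorem:main}(3) without assuming finite generation. For $n=2$ this follows from \cite{CGHHL1,CGHHL2}, by which all orbits are then irrationally elliptic and have mean indices of one sign. For $n\geq3$ we have neither a proof nor a counterexample. Our method does not exclude orbits of mean index zero that are not extremal, such as hyperbolic orbits of index $0$.

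\section{The Floer homology groups that we use}

On an exact symplectic manifold with $\omega=d\lambda$ we define $X_H$ by $\omega(X_H,\cdot)=-dH$. The action of a loop $o:\R/\Z\to W$ is
\[A_H(o)=\int o^*\lambda-\int_0^1H_t(o(t))\,dt.\]
Floer trajectories are negative gradient lines of $A_H$, and continuation maps go from smaller Hamiltonians to larger ones. A non-degenerate minimum of a $C^2$ small Hamiltonian has index $n$. This gives the same grading as in \cite{McL}. We put $d=n-1$.

\subsection{Symplectic homology}

For $a>0$ not a period, let $SH^{<a}_*(M)$ be the Floer homology of an admissible Hamiltonian of slope $a$. The direct limit of these groups is $SH_*(M)$. Each isolated Reeb orbit $\gamma$ has a local symplectic homology group $SH_*(\gamma)$ \cite[Section 2.4]{McL}. When there are finitely many simple orbits, we have the following standard facts \cite{McL,Se,CO}.

\begin{enumerate}
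\item[(S1)] For small $a$ we have $SH_k^{<a}(M)=H^{n-k}(M)$. If $T$ is the only period between $a$ and $a'$, there is a long exact sequence
\[\cdots\to SH_k^{<a}(M)\to SH_k^{<a'}(M)\to\bigoplus_{\gamma\text{ of period }T}SH_k(\gamma)\to\cdots.\]
\item[(S2)] The product is associative and commutative up to sign. It is induced by maps $SH_j^{<a}(M)\otimes SH_k^{<a'}(M)\to SH_{j+k-n}^{<a+a'}(M)$.
\end{enumerate}

For $x\in SH_k(M)$, let $c(x)\geq 0$ be the infimum of those $a$ such that $x$ comes from $SH^{<a}_k(M)$. By (S2) we have $c(xy)\leq c(x)+c(y)$. By (S1), if $x\neq0$ and $|k|>n$, then there is an orbit $\gamma$ of period $c(x)$ with $SH_k(\gamma)\neq0$.

\subsection{Local Floer homology of a Reeb orbit}

The return map $\varphi$ of a Reeb orbit $\gamma$ is a germ of a symplectomorphism of $(\R^{2d},0)$. We say that $\gamma$ is isolated if $0$ is an isolated fixed point of $\varphi$. In that case $CH_*(\gamma)$ denotes the local Floer homology of $\varphi$. Its grading and the mean index $\Delta(\gamma)$ are defined by a trivialization along $\gamma$. We use the following results from \cite{GG1} and \cite[Theorem 3.1 and Lemma 3.4]{McL}.

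\begin{enumerate}
\item[(L1)] $\Delta(\gamma^m)=m\Delta(\gamma)$, and $CH_k(\gamma)=0$ unless $|k-\Delta(\gamma)|\leq d$.
\item[(L2)] The rank of $SH_k(\gamma)$ is at most that of $CH_k(\gamma)\oplus CH_{k-1}(\gamma)$.
\item[(L3)] If all iterates of $\gamma$ are isolated, then the total rank of $SH_*(\gamma^m)$ is bounded independently of $m$.
\end{enumerate}

\begin{defn}\label{defn:extremal}
An isolated Reeb orbit $\gamma$ is extremal of sign $\sigma\in\{1,-1\}$ if $\Delta(\gamma)$ is an integer and $CH_{\Delta(\gamma)+\sigma d}(\gamma)\neq0$ over some field.
\end{defn}

This does not depend on the trivialization. If $\gamma$ is extremal, then $D\varphi(0)$ is unipotent \cite[(MI4)]{GG1}. After a linear symplectic change of coordinates it is therefore as close to the identity as we wish. Then $\varphi$ has a generating function $F$ with small Hessian, defined by $F(0)=0$ and
\begin{equation}\label{eq:generating}
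\varphi\big(\zeta-\tfrac12X_F(\zeta)\big)=\zeta+\tfrac12X_F(\zeta).
\end{equation}
The group $CH_{\Delta(\gamma)+j}(\gamma)$ is the local Morse homology of $F$ in degree $d-j$ \cite[Sections 3 and 6]{Gi}, \cite[Section 3]{GG1}. This identification works over any field. It also works for any Lagrangian complement to the diagonal used to define $F$, since a path of complements gives a path of functions with a uniformly isolated critical point. Local Morse homology is non-zero in degree $0$ only at a strict minimum, and in degree $2d$ only at a strict maximum. So we have:

\begin{enumerate}
\item[(L4)] If $\gamma$ is extremal of sign $\sigma$, then $D\varphi(0)$ is unipotent and $\sigma F>0$ on a punctured neighbourhood of $0$.
\end{enumerate}

\subsection{Short action windows}\label{section:windows}

Let $(Y,\alpha)$ be a closed contact manifold, and let $W=(0,\infty)\times Y$ with $\lambda=r\alpha$. Consider Hamiltonians that are constant on $\{r\leq\frac14\}$ and, for large $r$, linear in $r$ with a positive slope that is not a period. In these two regions we use one fixed cylindrical almost complex structure.

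A solution of Floer's equation is holomorphic where $r<\frac14$. By monotonicity there is $e_0>0$, independent of the Hamiltonian, such that a solution with ends in $\{r>\frac14\}$ and energy less than $e_0$ stays in $\{r>\frac18\}$. The maximum principle bounds $r$ from above.

Let $I$ be an open interval of length less than $e_0$ whose endpoints are not actions. Suppose that the orbits with action in $I$ lie in $\{r>\frac14\}$. Every solution that enters the construction of Floer homology in the window $I$ has energy less than $e_0$. So the usual construction gives a complex $CF^I(H)$ over $\Z/2\Z$, which we need not grade, with homology $HF^I(H)$. There are continuation maps for $H\leq H'$, which compose in the usual way. They commute with the maps $HF^{(a,a')}\to HF^{(a,a'')}$ for $a'<a''$, and the latter map is an isomorphism if no action lies in $[a',a'']$.

We also use $HF^I_*$ for Hamiltonians on $\C^d$ that are constant outside a ball, when the action of the constant orbits near infinity is not in $\overline I$. It is invariant under deformations during which the endpoints of $I$ are never actions.

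\section{Iterates of an extremal Reeb orbit}

In this section we prove Theorem \ref{theorem:extremal}. Throughout, $\dim Y=2d+1=2n-1\geq3$, the orbit $\gamma$ is extremal of sign $\sigma$ and period $T$, and Floer homology has coefficients in $\Z/2\Z$.

\subsection{Coordinates near the orbit}

The first lemma is a version of the description of degenerate maxima in \cite{Hi2,Gi}. We include a proof of the precise form that we need.

\begin{lemma}\label{lemma:generator}
The return map $\varphi$ is the time $1$ map of a Hamiltonian $K_\theta$, $\theta\in\R/\Z$, with these properties:
\begin{enumerate}
\item $K_\theta(0)=0$, and $\sigma K_\theta>0$ on a punctured neighbourhood of $0$ that is independent of $\theta$.
\item For each $\eta>0$ there is a symplectic basis in which all the Hessians of $K_\theta$ at $0$ have norm less than $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:generator}]
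Let $F$ be as in (L4), with Hessian of norm at most $\eta_0\leq\frac12$ near $0$. Since $\sigma F\geq0$, Taylor's formula gives $|\nabla F|^2\leq2\eta_0|F|$ near $0$.

Let $\varphi_s$ be defined by \eqref{eq:generating} with $sF$ in place of $F$. Differentiating in $s$ shows that this isotopy is generated by the Hamiltonian $L_s$ with $L_s(\zeta+\frac s2X_F(\zeta))=F(\zeta)$. Because $dF(X_F)=0$, we have
\[\big|F(\zeta+\tfrac s2X_F(\zeta))-F(\zeta)\big|\leq\tfrac18\eta_0|\nabla F(\zeta)|^2\leq\tfrac14\eta_0^2|F(\zeta)|.\]
Hence $|L_s-F|\leq\eta_0^2|F|$.

Let $\psi^s$ be the flow of $F$, which preserves $F$. The isotopy $\chi_s=\psi^{-s}\varphi_s$ is generated by $E_s=(L_s-F)\circ\psi^s$, and $|E_s|\leq\eta_0^2|F|$. Choose $j:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$, with $0\leq j'\leq2$. The isotopy $\psi^\theta\chi_{j(\theta)}$ ends at $\varphi$ and is generated by
\[K_\theta=F+j'(\theta)\,E_{j(\theta)}\circ\psi^{-\theta}.\]
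This is periodic in $\theta$ and satisfies $\frac12\sigma F\leq\sigma K_\theta\leq2\sigma F$. This proves (1).

Let $S\geq0$ be the Hessian of $\sigma F$ at $0$, and let $J$ be the standard complex structure. Since $D\varphi(0)$ is unipotent, $JS$ is nilpotent. So the eigenvalues of $J(S+s\,\mathrm{Id})$ tend to $0$ as $s\to0^+$. Williamson's normal form for the positive definite form $S+s\,\mathrm{Id}$ then gives symplectic bases in which $S$ is arbitrarily small. The Hessian of $\sigma K_\theta$ lies between $0$ and $2S$, so (2) follows.
\end{proof}

Suppose that $\gamma$ covers a simple orbit $q$ times. Pass to the $q$-fold cyclic cover of a tubular neighbourhood, where $\gamma$ lifts to a simple orbit. Let $\lambda_0$ be the radial primitive of the symplectic form on $\R^{2d}$.

\begin{lemma}\label{lemma:coordinates}
Near the lift of $\{1\}\times\gamma$, the symplectization of this cover has coordinates $(p,\theta,w)\in\R\times\R/\Z\times\R^{2d}$ with the following properties. We have $\lambda=p\,d\theta+\lambda_0(w)$, and the orbit is $\{p=T,\ w=0\}$. The function
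\[k:=\sigma(Tr-p)\]
vanishes where $w=0$ and is positive elsewhere. Its Hessian at $(T,\theta,0)$ is the Hessian of $\sigma K_\theta(w)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:coordinates}]
Take a transversal to the orbit, with the symplectic coordinates used in Lemma \ref{lemma:generator}. After sliding it along the Reeb flow we may assume that $\alpha$ restricts to $\lambda_0$ on it. The return time is then the primitive of $\varphi^*\lambda_0-\lambda_0$ that equals $T$ at $0$.

The form $(T-K_\theta(z))\,d\theta+\lambda_0(z)$ is a contact form near $\R/\Z\times\{0\}$. It restricts to $\lambda_0$ on $\{\theta=0\}$, and it has return map $\varphi$ and period $T$. So it has the same return time as $\alpha$, and the two Reeb flows identify the two forms near their orbits.

Now put $p=r(T-K_\theta(z))$ and $w=\sqrt r\,z$. Then $\lambda=p\,d\theta+\lambda_0(w)$ and $k=\sigma rK_\theta(w/\sqrt r)$. The claims follow from Lemma \ref{lemma:generator}.
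\end{proof}

Write $v=(x,y)\in\R^2$, with the form $dx\wedge dy$, and let
\[U_j=\{(v,w):|v|\leq j\rho,\ |w|\leq j\rho\}.\]
For an integer $m\geq1$ and $t\in\R/\Z$, let $\Psi_t:U_4\to W$ be the map
\[(x,y,w)\mapsto(p,\theta,w)=(T+x,\ y+\sigma mt,\ w)\]
followed by the covering projection. The projection is injective on sets of small diameter. So we can fix $\rho>0$, {\it independent of} $m$, such that every $\Psi_t$ is a symplectic embedding into $\{\frac12<r<\frac32\}$. Put $o(t)=\Psi_t(0)$.

The substitution $u(s,t)=\Psi_t(\tilde u(s,t))$ turns Floer's equation for a Hamiltonian $H$ into Floer's equation for
\[H^\Psi_t:=H_t\circ\Psi_t-\sigma m(T+x).\]
It preserves energy. A direct computation shows that it also preserves the action of loops, where we use the primitive $x\,dy+\lambda_0$ on $U_4$.

\subsection{The local model}

The model is the sum of a saddle in $v$ and a well in $w$. It does not depend on $m$.

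Choose a function on $\R^2$ that equals $x^2-y^2$ near $0$, is negative on the rest of the $y$-axis, equals $-1$ for $|v|\geq\rho$, and has no critical point at level $0$ other than the origin. Let $Q$ be a positive multiple of it, so small that all its $1$-periodic orbits are constant and the origin is a non-degenerate orbit of index $0$. There are constants $C,c,e_Q>0$ such that
\begin{equation}\label{eq:saddle}
Q(v)+c|v|^2\leq Cx^2\quad\text{for }|v|\leq4\rho,
\end{equation}
and such that $|Q|\geq e_Q$ at every critical point other than the origin. It is enough to prove Theorem \ref{theorem:extremal} for small $\eps$, so we fix
\[0<\eps<\min\big(T,\ 1,\ \tfrac12e_0,\ \tfrac12e_Q,\ \tfrac18\pi\rho^2\big).\]

Choose $0<s_0<s_1<s_2<\eps/4$ and a smooth function $g:[0,\infty)\to\R$ such that:
\begin{itemize}
\item $g=0$ on $[0,s_0]$, and $g$ is constant on $[\eps/4,\infty)$;
\item $0<g'<1$ on $(s_0,s_1)$, $\ 1<g'<2$ on $(s_1,s_2)$, and $0\leq g'<1$ on $(s_2,\infty)$;
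\item $\delta_0:=g(s_2)-s_2>0$.
\end{itemize}
Let $\beta$ be a non-decreasing smooth function with $\beta(s)=s$ on $[0,s_0]$ that is constant on $[\frac12(s_0+s_1),\infty)$. Put
\[g_a=g+a\beta,\qquad f_a(w)=g_a(\pi|w|^2).\]
The function $f_a$ is constant for $|w|\geq\rho$, and $f_0$ vanishes near $w=0$.

\begin{lemma}\label{lemma:well}
Let $a>0$ be small and let $0<\delta<\delta_0$. Every $1$-periodic orbit of $f_a$ has action in $(-\eps/2,\eps/4)$. Those of action greater than $-\delta$ are the origin, which has action $0$ and index $d$, and a sphere of orbits of positive action in $\{|w|<\rho\}$. The origin is a cycle whose class in $HF_*^{(-\delta,\eps)}(f_a)$ is zero.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:well}]
Apart from the origin, the orbits lie on the spheres $\pi|w|^2=s$ with $g_a'(s)\in\{0,1\}$, and they have action $sg_a'(s)-g_a(s)$. For $s=s_1$ this lies in $(0,\eps/4)$. For $s\geq s_2$ it lies in $(-\eps/2,-\delta_0]$. No other values of $s$ occur. The origin has the least action in the window, so it is a cycle.

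Choose $\tilde g$ with $\tilde g(0)=0$ that agrees with $g_a$ on a neighbourhood of $[s_2,\infty)$, satisfies $1<\tilde g'<2$ on $[0,s_2)$, and satisfies $\tilde g(s)-s<\delta$ on $[0,s_1]$. Consider any convex combination of $g_a$ and $\tilde g$. Its orbits with $s\leq s_1$ have action in $(-\delta,\eps/4)$. It has no orbits with $s_1<s<s_2$, and its orbits with $s\geq s_2$ are those of $f_a$.

So the Floer homology in the window $(-\delta,\eps)$ is the same for $g_a$ and $\tilde g$. For $\tilde g$ the only generator is the origin, which now has index $3d$. Since $d\geq1$, the group in degree $d$ vanishes.
\end{proof}

Next we show that the model splits off from the rest of the Floer complex, whatever the Hamiltonian does elsewhere. The idea of such a splitting is taken from \cite{GG2}.

Let $f$ be a small time dependent perturbation of $f_a$, supported near the sphere $\pi|w|^2=s_1$, that makes the orbits there non-degenerate. Let $H^0$ be a Hamiltonian as in Section \ref{section:windows} with $(H^0)^\Psi=Q+f$ on $U_3$. On $\Psi_t(U_3)$ we use the push forward of a product almost complex structure. Its factors are regular for $Q$ and $f$, and are standard for $|v|\geq\rho$ and for $|w|\geq\rho$ respectively.

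\begin{lemma}\label{lemma:splitting}
Let $0<\delta<\delta_0$, and let $I$ be $(-\delta,\delta)$ or $(-\delta,\eps)$. Then $CF^I(f)$ is a direct summand of the complex $CF^I(H^0)$, and the origin corresponds to $o$. Hence $o$ is a cycle in both windows, and its class in $HF^{(-\delta,\eps)}(H^0)$ is zero.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:splitting}]
The flow of $Q+f$ preserves $U_3$. So an orbit of $H^0$ either lies in $\Psi_t(U_3)$ for all $t$ or for no $t$. We call it {\it inner} in the first case. An inner orbit is a pair consisting of a critical point of $Q$ and an orbit of $f$. If its action is in $I$, then Lemma \ref{lemma:well} gives $|Q|<2\eps<e_Q$ at this critical point. So the critical point is the origin, and the orbit lies in the interior of $U_1$.

Let $u$ be a trajectory between orbits with action in $I$, at least one of them inner. Its energy is less than $2\eps<\pi\rho^2/4$. We claim that $u(s,t)\in\Psi_t(U_2)$ for all $(s,t)$. Write $u=\Psi_t(v,w)$ wherever $u$ lies in $\Psi_t(U_3)$. For a suitable orientation of the cylinder, $v$ is holomorphic where $|v|>\rho$, and $w$ is holomorphic where $|w|>\rho$. We use the fact that a non-constant proper holomorphic curve through the centre of a Euclidean ball of radius $\rho/2$ has area at least $\pi\rho^2/4$.

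Suppose first that at some point both $|v|$ and $|w|$ lie in $[\frac32\rho,\frac52\rho]$. Then $(v,w)$ is holomorphic over the ball of radius $\rho/2$ around its value at that point. It is proper there, because the ends of $u$ avoid the closure of this ball. Its area is too large, so there is no such point.

If the claim fails, then at some point $z_0$ we have $\max(|v|,|w|)=2\rho$. Say $|v(z_0)|=2\rho$; the other case is identical. Let $Z$ be the component containing $z_0$ of the set where $u$ lies in the interior of $\Psi_t(U_3)$ and $|v-v(z_0)|<\rho/2$. By the previous paragraph $|w|<\frac32\rho$ at $z_0$, and hence on all of $Z$. So $v$ is a proper holomorphic map from $Z$ to a disc of radius $\rho/2$. It is not constant, since $Z$ is not compact. Again the area is too large, and the claim follows.

Thus both ends of $u$ are inner. The component $v$ is a trajectory of $Q$ from the origin to itself, so it is constant. The component $w$ is a trajectory of $f$. Conversely, by the maximum principle every trajectory of $f$ in the window stays in $\{|w|\leq\rho\}$. This identifies the summand. The last statement now follows from Lemma \ref{lemma:well}.
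\end{proof}

\subsection{Comparison with the Reeb flow}

Given $m$, choose $\kappa>\max(2mT+4,\ 2CT^2)$. Let $H=h(r)$, where
\[h(r)=\sigma mTr+\kappa(r-1)^2\qquad\text{for }\tfrac12\leq r\leq\tfrac32.\]
For $r\leq\frac12$ we take $h$ non-increasing, and constant for $r\leq\frac14$. For $r\geq\frac32$ we take $h$ convex, and eventually linear with a slope that is not a period.

An orbit of $H$ at level $r$ has action $rh'(r)-h(r)$. This is less than $-1$ for $r\leq\frac12$ and greater than $1$ for $r\geq\frac32$. In between it equals $\kappa(r^2-1)$. If the action $A$ lies in $(0,\eps]$, then $r>1$ and $h'(r)-\sigma mT=2A/(r+1)$ lies in $(0,\eps)$. The corresponding Reeb orbit has period $T'=|h'(r)|$, and $0<\sigma(T'-mT)<\eps$. So our goal is to show that $H$ has an orbit with action in $(0,\eps]$.

The loop $o$ is an orbit of $H$ of action $0$. By Lemma \ref{lemma:coordinates},
\[H^\Psi=mk+\kappa T^{-2}(x+\sigma k)^2.\]

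\begin{lemma}\label{lemma:inequality}
There is an $m_0$ such that $H^\Psi\geq Q+f_0+c|v|^2$ on $U_4$ for all $m\geq m_0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:inequality}]
By \eqref{eq:saddle} we have $Q+c|v|^2\leq2C(x+\sigma k)^2+2Ck^2$. Hence
\[H^\Psi-Q-c|v|^2\geq(m-2C\max k)\,k.\]
The function $k$ does not depend on $m$ in the coordinates $(p,\theta,w)$, and it has a positive lower bound on the support of $f_0$. So the right hand side is at least $f_0$ for large $m$.
\end{proof}

From now on $m\geq m_0$ is fixed. Let $\mathcal F=\{1\}\times\mathrm{image}(\gamma)\subset W$. We need two non-negative functions with compact support in $\{\frac12<r<\frac32\}$.

The first function $D$ is the squared distance to $\mathcal F$ near $\mathcal F$, and it is positive at all other points of the sets $\Psi_t(U_4)$. There is a constant $c_1>0$ with $D\circ\Psi_t\geq c_1(x^2+|w|^2)$ on $U_4$.

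For the second, choose a smooth map $\vartheta$ from a neighbourhood of $\mathcal F$ to $\R/\Z$ that restricts to a constant speed parameterization of the circle $\mathcal F$. Let $\nu_t$ be $1-\cos2\pi(\vartheta-\vartheta(o(t)))$, multiplied by a cutoff function equal to $1$ near $\mathcal F$. It vanishes to second order at $o(t)$.

\begin{lemma}\label{lemma:index}
For all small $a>0$, the circle of orbits of $H+aD$ obtained by shifting $o$ in time is transversally non-degenerate. If $\eta>0$ is small enough in terms of $a$, then $o$ is a non-degenerate orbit of $H+aD-\eta\nu$. Its index in the trivialization given by $\Psi$ is $d$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:index}]
The Hessian $S_t$ of $(H+aD)^\Psi_t$ at the origin is non-negative, and its kernel is the $y$-axis. For $a=0$ the Hessian is $2\kappa T^{-2}x^2$ plus $m$ times the Hessian of $\sigma K_{\sigma mt}$. By rescaling $(x,y)$ and using Lemma \ref{lemma:generator}(2), we find a symplectic basis in which $\|S_t\|<1$ for all small $a$.

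Let $\xi$ be a periodic solution of $\dot\xi=JS_t\xi$, with mean $\xi_0$. Then $\int S_t\xi\,dt=0$, so Wirtinger's inequality gives
\[\int\langle S_t\xi,\xi\rangle=\int\langle S_t\xi,\xi-\xi_0\rangle\leq\frac1{2\pi}\int|S_t\xi|^2\leq\frac1{2\pi}\int\langle S_t\xi,\xi\rangle.\]
Hence $S_t\xi=0$, and $\xi$ is a constant vector on the $y$-axis. This is transversal non-degeneracy.

The same argument shows that every loop of positive definite matrices of norm less than $1$ gives a non-degenerate path. These loops form a convex set, so they all have index $n$. In particular $S_t+\eta\,\mathrm{Id}$ has index $n$. The Hessian of $\nu_t\circ\Psi_t$ is positive on the $y$-axis. So subtracting $\eta\nu$ moves the simple zero eigenvalue of the asymptotic operator in the opposite direction, which gives a non-degenerate orbit of index $n-1=d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:extremal}]
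Suppose that $H$ has no orbit with action in $(0,\eps]$. We construct Hamiltonians $H^0\leq H^1\leq H^2$ that agree along $o$, making the choices in the following order.

{\it Step 1.} Fix $a_2>0$ small enough for Lemma \ref{lemma:index}. By \cite[Lemma 2.1 and Proposition 2.2]{CFHW}, for small $\eta$ the Hamiltonian $H+a_2D-\eta\nu$ has exactly two orbits near our circle of orbits, and their local Floer homology is $H_*(S^1,\Z/2\Z)$. So the local differential vanishes. One of the two orbits is $o$.

The circle is an isolated family of orbits of $H+a_2D$. By the compactness argument that defines local Floer homology, there is an $e_1>0$ with the following property. For all Hamiltonians close enough to $H+a_2D$, a trajectory of energy less than $e_1$ with one end near the circle remains near the circle. Choose $0<\delta<\min(\delta_0,e_1/2)$ such that $\pm\delta$ are not actions of $H$ or of $H+a_2D$.

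{\it Step 2.} Choose $0<a_1<a_2$ so small that $H+a_1D$ has no orbit with action in $\{-\delta\}\cup[\delta,\eps]$. Choose $a_0>0$, small enough for Lemma \ref{lemma:well}, with $f_{a_0}-f_0\leq\frac12a_1c_1|w|^2$. Finally choose $\eta>0$ very small and put
\[H^1=H+a_1D-\eta\nu,\qquad H^2=H+a_2D-\eta\nu.\]
Then $H^1$ also has no orbit with action in $\{-\delta\}\cup[\delta,\eps]$. Since $\nu_t\circ\Psi_t=O(|v|^2+|w|^2)$, Lemma \ref{lemma:inequality} gives
\[Q+f_{a_0}\leq(H^1)^\Psi\quad\text{on }U_4,\]
with equality only at the origin. Using a cutoff function, we obtain $H^0\leq H^1$ with $(H^0)^\Psi=Q+f_{a_0}$ on $U_3$ and $H^0_t=H^1_t$ outside $\Psi_t(U_4)$.

We now make arbitrarily small further perturbations, vanishing near $o$ and preserving $H^0\leq H^1\leq H^2$. After these, all orbits with action in $[-\delta,\eps]$ are non-degenerate and none has action $\pm\delta$ or $\eps$. On $\Psi_t(U_3)$ we perturb $H^0$ only by replacing $f_{a_0}$ with $f$, as in Lemma \ref{lemma:splitting}.

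{\it Step 3.} Consider the commutative diagram
\[\xymatrix{
HF^{(-\delta,\delta)}(H^0)\ar[r]\ar[d]&HF^{(-\delta,\delta)}(H^1)\ar[r]\ar[d]^{\cong}&HF^{(-\delta,\delta)}(H^2)\\
HF^{(-\delta,\eps)}(H^0)\ar[r]&HF^{(-\delta,\eps)}(H^1).}\]
The middle vertical map is an isomorphism by Step 2. By Lemma \ref{lemma:splitting}, the left vertical map sends $[o]$ to zero. So the composition along the top row sends $[o]$ to zero as well. We will show that it does not.

By Step 1, the two orbits of $H^2$ near the circle span a direct summand of $CF^{(-\delta,\delta)}(H^2)$ with zero differential. So it is enough to show that the continuation map from $H^0$ to $H^2$ sends $o$ to a chain in which $o$ has coefficient $1$. The argument is the one used for constant solutions in \cite{KL}.

Take a monotone linear homotopy $H^s$ from $H^0$ to $H^2$. The loop $o$ is an orbit of action $0$ for every $s$. A solution from $o$ to $o$ therefore has zero energy, so it is the constant solution $u(s,t)=o(t)$.

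It remains to check that this solution is regular. The orbit $o$ has index $0+d$ for $H^0$, and index $d$ for $H^2$ by Lemma \ref{lemma:index}. So the linearized operator has Fredholm index $0$. Let $q_s$ be the Hessian of $A_{H^s}$ at $o$. The function $\partial_sH^s$ is non-negative and vanishes along $o$, so $\partial_sq_s\leq0$. An element $\xi$ of the kernel satisfies
\[\frac d{ds}q_s(\xi(s))=(\partial_sq_s)(\xi(s))-2\|\partial_s\xi\|^2.\]
It decays at both ends, so integration gives $\partial_s\xi=0$, and hence $\xi=0$. Thus the solution is regular and the coefficient is $1$. This contradiction proves the first statement of the theorem.

{\it Step 4.} Let $\mathcal T$ be the set of periods of simple orbits, and suppose that $\sum_{t\in\mathcal T}1/t<\infty$. For $t\in\mathcal T$ and $\eps<T$, let $E(t,\eps)$ be the set of $m$ such that $0<\sigma(lt-mT)<\eps$ for some integer $l\geq1$. By the first statement, these sets together contain all large $m$.

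Each $l$ accounts for at most one $m$, so $E(t,\eps)$ has at most $2NT/t$ elements in $[1,N]$. Hence there is a finite set $\mathcal T_0\subset\mathcal T$, independent of $\eps$, such that the sets $E(t,\eps)$ with $t\notin\mathcal T_0$ cover at most $N/2$ integers in $[1,N]$.

Now let $t\in\mathcal T_0$. If $t/T$ is rational, then $E(t,\eps)$ is empty for small $\eps$. Otherwise it has density at most $\eps/t$, by equidistribution. So for small $\eps$ the union of all the sets $E(t,\eps)$ has upper density less than $1$. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}

Recall the setting of Theorem \ref{theorem:main}: $n\geq2$, and $\partial M$ has finitely many simple Reeb orbits. Call them $\gamma_1,\dots,\gamma_l$. Let $T_i$ be their periods and $\Delta_i$ their mean indices.

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Every orbit $\gamma_i^m$ is isolated, and by Theorem \ref{theorem:extremal} none of them is extremal. So the inequality in (L1) is strict, and (L2) gives
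\begin{equation}\label{eq:strict}
SH_k(\gamma_i^m)\neq0\quad\Longrightarrow\quad m\Delta_i+1-n<k<m\Delta_i+n.
\end{equation}

(1) By (S1), the rank of $SH_k(M)$ is at most the rank of
\[H^{n-k}(M)\oplus\bigoplus_{i,m}SH_k(\gamma_i^m).\]
If $\Delta_i\neq0$, then by \eqref{eq:strict} at most $1+(2n-1)/|\Delta_i|$ values of $m$ contribute to a given degree. By (L3) their ranks are uniformly bounded. If $\Delta_i=0$, then by \eqref{eq:strict} the iterates of $\gamma_i$ contribute only to the degrees $2-n,\dots,n-1$. This proves (1).

(2) Suppose that $x\in SH_{n-j}(M)$ is not nilpotent, where $j>0$. The sequence $c(x^k)$ is subadditive, so
\[L:=\lim_{k\to\infty}\frac{c(x^k)}k=\inf_{k\geq1}\frac{c(x^k)}k.\]
The class $x^k$ is non-zero and has degree $n-kj$. So for large $k$ there is an orbit $\gamma_i^{m_k}$ with
\[c(x^k)=m_kT_i,\qquad SH_{n-kj}(\gamma_i^{m_k})\neq0.\]
Pass to an infinite set of $k$ for which $i$ is the same. By \eqref{eq:strict}, the number $t_k:=m_k\Delta_i+kj$ satisfies $0<t_k<2n-1$. Hence $\Delta_i<0$ and
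\[c(x^k)=\frac{T_i}{|\Delta_i|}(kj-t_k).\]
Dividing by $k$ and passing to the limit gives $L=jT_i/|\Delta_i|$. Since $t_k>0$, we get $c(x^k)<kL$. This contradicts the description of $L$ as an infimum.

(3) Choose finitely many homogeneous generators. They commute up to sign. Those of degree less than $n$ are nilpotent by (2). Those of degree $n$ satisfy monic polynomial equations, because $SH_n(M)$ is finite dimensional by (1).

So $SH_*(M)$ is spanned by the products of a fixed finite set of homogeneous elements with monomials in the generators of degree greater than $n$. Multiplication by such a generator strictly raises the degree. Hence $SH_k(M)$ has finite rank for every $k$ and vanishes for $k\ll0$. Together with (1), this gives a bound that holds in all degrees.
\end{proof}

\section{Liouville domains with periodic Reeb flow}\label{section:periodic}

This section contains the proof of Theorem \ref{theorem:periodic}. The coefficient field is $\Z/2\Z$, and we write $Y=\partial M$. The cylindrical coordinate $r$ generates a circle action $\mathcal R^t$ on the symplectization of $Y$. All periods lie in $\frac1N\Z$ for some $N$, and an orbit of period $T$ has mean index $\mu T$.

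The filtration by period gives the Morse--Bott spectral sequence converging to $SH_*(M)$; see \cite[Section 3]{Se} and \cite[Appendix B]{KvK}. On the page $E^1$, the column $T=0$ is $H^{n-*}(M)$. The column $T>0$ is a sum over the components $Z$ of the fixed set of $\mathcal R^T$ in $Y$. Suppose that $\dim Z=2e+1$, and that $\mathcal R^T$ rotates the normal bundle of $Z$ by the angles $2\pi\theta_1,\dots,2\pi\theta_{d-e}$, where $0<\theta_i<1$. Then $Z$ contributes $H_*(Z)$, with degrees raised by
\begin{equation}\label{eq:shift}
\mu T-e+\sum_i(1-2\theta_i).
\end{equation}
Here $\mu T\equiv2\sum\theta_i$ modulo $2$. In particular, for every $T\geq0$ the column $T$ lies in the degrees $[\mu T+1-n,\mu T+n]$. For an integer $k\geq1$ the column $k$ is $H^{\mu k+n-*}(Y)$. We write $u_k$ for its generator in degree $\mu k+n$.

On chains, the pair of pants product satisfies the Leibniz rule and does not increase the total action. We may use Hamiltonians whose actions are much closer than $1/N$ to the periods, so the product respects the filtration. Thus we have a spectral sequence of algebras, which is commutative and associative from $E^1$ onwards. (See \cite{GP} for a detailed account in the case of divisor complements.) The next lemma is of the same kind as results in \cite{GP,Ue}.

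\begin{lemma}\label{lemma:product}
On the page $E^1$ we have $u_ku_l=u_{k+l}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:product}]
Take an admissible convex Hamiltonian $h(r)$ with $h'(r_0)=1$ and $h''(r_0)>0$. Let $f\geq0$ be a Morse function on $Y$ with a single local minimum $y_0$, where $f(y_0)=0$. Extend $f$ to the completion by a cutoff function of $r$ that equals $1$ near $r_0$. For small $\eta>0$ put
\[F_t=h(r)+\eta f\circ\mathcal R^{-t}.\]
Near $\{r_0\}\times Y$, the flow of $kF_{kt}$ is $\mathcal R^{kt}$ composed with the flow of $kG$, where $G=h(r)-r+\eta f$. The function $G$ has a non-degenerate minimum at $z_0=(r_0,y_0)$. So $u_k$ is represented by the orbit $\mathcal R^{kt}(z_0)$ of $kF_{kt}$, which is the only generator of its degree near this level.

Let $\Sigma$ be a pair of pants. Choose $\vartheta:\Sigma\to\R/\Z$ equal to $kt$ and $lt$ on the two inputs and to $(k+l)t$ on the output. We compute the product using the Hamiltonian $1$-form $F_\vartheta\,d\vartheta$. It has zero curvature, so the energy of a solution is the difference of the actions.

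The actions of our three orbits add up exactly, so a solution joining them has zero energy. Hence it is $u=\mathcal R^\vartheta(z_0)$. The linearized operator at $u$ has index $0$, by the degrees of $u_k$, $u_l$ and $u_{k+l}$.

The substitution $u=\mathcal R^\vartheta(\tilde u)$ turns the equation into the one for $G\,d\vartheta$, and turns $u$ into the constant map at $z_0$. Let $G_2$ be the quadratic part of $G$ at $z_0$. The energy identity for $G_2$ shows that an element $\xi$ of the kernel satisfies $d\xi=X_{G_2}(\xi)\,d\vartheta$. So $G_2(\xi)$ is constant. Since $\xi$ decays and $G_2$ is positive definite, $\xi=0$. Thus $u$ is regular, and the coefficient of $u_{k+l}$ in $u_ku_l$ is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:periodic}]
Suppose first that $\mu<0$. A non-zero differential from $u_k$ to the column $T<k$ requires $\mu k+n-1\geq\mu T+1-n$. This says that $k-T\leq(2n-2)/|\mu|$. So there is an $R$, independent of $k$, such that $u_k$ is a permanent cycle once it survives to $E^{R+1}$.

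In characteristic $2$, the square of an element of $E^j$ is a cycle on that page. By induction and Lemma \ref{lemma:product}, the class $u_{2^R}=u_1^{2^R}$ survives to $E^{R+1}$. So it is a permanent cycle, and so are its powers $u_{2^Rl}$.

No $u_k$ is a boundary, since the columns $T>k$ lie in degrees less than $\mu k+n$. So $u_{2^R}$ is not nilpotent on $E^\infty$. Any class in $SH_{n+2^R\mu}(M)$ that represents it is therefore not nilpotent. This proves (1).

Now suppose that $\mu=0$ and $H^1(Y,\Z/2\Z)=0$. If $T$ is not an integer, then $e<d$ for each component $Z$, because $Y$ is connected and $1$ is the least common period. Then $\sum\theta_i$ is a positive integer. By \eqref{eq:shift}, $Z$ contributes only in degrees at most
\[(e+1)+(d-e)-2=n-2.\]
Hence $E^1$ vanishes in degree $n+1$, and in degree $n-1$ it is the finite dimensional space $H^1(M)$. In degree $n$ it contains all the $u_k$. All but finitely many of these survive to $E^\infty$, so $SH_n(M)$ has infinite rank. This proves (2).
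\end{proof}

\end{document}
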